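\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{rmk}{Remark}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbb I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title{Global Existence and Blow Up for the Oldroyd-B Model in Stokes Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and finite time blow up results for the Oldroyd-B model with transported polymer density, coupled to the steady Stokes system in $\R^d$, $d\ge2$, in the class $C^\alpha\cap L^1$. Constantin and Sun obtained global solutions when the $L^\infty$ norm of the density and stress, multiplied by a logarithm of their other norms, is small. We extend their theorem to a larger set of data. It contains arbitrarily large densities and stresses, provided the initial viscous dissipation is small, and the solutions relax at the optimal exponential rate. We also show that the logarithm cannot be weakened. For small $\alpha$ there are compactly supported data, with nonnegative density and stress, which are arbitrarily small in $L^\infty$, miss the Constantin--Sun condition only by a fixed factor, and blow up in finite time.
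\end{abstract}

\maketitle

\section{Introduction}
A dilute polymer solution can be described as a Newtonian solvent carrying elastic dumbbells (\cite{de}). The flow moves and stretches the dumbbells, and they act on the flow through an added stress. When the springs are Hookean, the first even moments of the distribution of dumbbells obey closed equations. These moments are the number density $\rho$ and the added stress $\sigma$, and their equations form the Oldroyd-B model. The density is transported, and the reduced stress $\tau=\sigma-\rho\I$ is transported, stretched and damped. If inertia is neglected, the velocity gradient is a singular integral of $\tau$. The stretching is then quadratic and nonlocal, and the question is when the damping is able to control it.

For constant density, local solutions and small global solutions have been known for a long time (\cite{gs}, \cite{cm}). The coupling constant need not be small (\cite{fhz}, \cite{zfz}). Breakdown criteria are in (\cite{cm}, \cite{kmt}, \cite{lmz}), and computations near stagnation points are in (\cite{ts}). If diffusion is added to the stress equation, there is global regularity in two dimensions (\cite{ck}, \cite{wzz}), and there are global solutions with large divergence-free initial stress (\cite{llz}). Without diffusion, mild ill-posedness in $L^\infty$ was proved for a two dimensional model with inertia (\cite{em}), and the large data problem in Stokes flow is listed as open, even in two dimensions, in (\cite{wzz}).

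The work closest to ours is that of Constantin and Sun (\cite{cs}), who allow a variable density and data in $C^\alpha\cap L^1$. The local theory in such classes was developed further in (\cite{c}, \cite{cl}). Let $M_1$, $M_\infty$, $M_\alpha$ be the $L^1$ norm, the $L^\infty$ norm and the H\"older seminorm of $(\rho_0,\tau_0)$, in units which absorb the Deborah number. Theorem 2 of (\cite{cs}) states that the solution is global and decays exponentially if
\be
B=M_\infty\left\{1+\log\left(1+M_\infty^{-1}M_\alpha^{\frac d{d+\alpha}}M_1^{\frac\alpha{d+\alpha}}\right)\right\}
\label{B}
\ee
is small. In this paper we weaken this hypothesis, and we show that the logarithm in it is the correct one.

In the second section we write the equations and the transport estimates that we need.

In the third section we derive an evolution equation for the velocity gradient. In this equation a nonnegative density is an additional damping, up to a commutator of lower order.

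In the fourth section we prove global existence (Theorem \ref{global}) under either of two conditions. The first is weaker than the smallness of $B$. The second places no restriction on the size of $\rho_0$ or of $\tau_0$, and asks only that $\|\nabla u_0\|_{L^2}$ lie below an explicit threshold. Up to a polynomial factor, the decay rate is twice the rate in (\cite{cs}), and this rate is optimal.

In the fifth section we prove finite time blow up for small $\alpha$, in every dimension $d\ge 2$ (Theorem \ref{blow}). The data have $M_\infty$ as small as we wish and $B$ bounded by a constant. For every $\alpha<1$ the same construction gives arbitrarily large growth under the same constraints. To our knowledge, this is the first proof of finite time blow up for the system. The density vanishes at the singular point, and we make no claim about smooth data or constant density.

The singular solution consists of infinitely many nested layers, each stretched by the nearly linear flow that the outer ones create. We take this architecture from the work of C\'ordoba, Mart\'inez-Zoroa and Zheng on the Euler equations (\cite{cmz}; see \cite{bc} for the sharp H\"older range). The dominance of a linear flow at small H\"older exponents goes back to Elgindi (\cite{e}). Two difficulties are particular to the present problem. First, the stress has to be nonnegative while the kernel which gives the strain changes sign, so the shape of the layers has to be designed. Second, the transverse components of the stress grow backward in time, which obstructs solving backward from the singular time as in (\cite{cmz}). We prescribe the shape of each layer at the final time and its orientation at the initial time, and we solve this two-point problem by a fixed point argument.

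\section{The stress equation: kinematic estimates}
We write $D_t=\partial_t+u\cdot\nabla$, $G=\nabla u$ with $G_{ij}=\partial_ju^i$, and $2S=G+G^\top$. For a matrix field, $(\dv f)^i=\partial_jf_{ij}$. The system is
\be
D_t\rho=0,\qquad D_t\tau+\tau=G\tau+\tau G^\top+2\rho S,
\label{ob}
\ee
\be
-\Delta u+\nabla q=\dv\tau,\qquad \dv u=0,
\label{stokes}
\ee
in $\R^d$, $d\ge2$, with $\tau$ symmetric and $u$ vanishing at infinity. In (\cite{cs}) the damping rate is $2\kappa_0$, the force is $k\dv\tau$, and the Deborah number is $D=k/\kappa_0$. That system becomes (\ref{ob}, \ref{stokes}) when time is measured in units of $(2\kappa_0)^{-1}$ and $\rho,\tau$ are multiplied by $D/2$. Our results therefore hold at every Deborah number. In our units the decay proved in (\cite{cs}) is $e^{-t/2}$.

We denote by $\|f\|_p$ the $L^p$ norm and by $[f]_\alpha$ the H\"older seminorm, $0<\alpha<1$. Matrices carry the Euclidean norm. We set
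$$
M_1=\|\rho_0\|_1+\|\tau_0\|_1,\quad M_\infty=\|\rho_0\|_\infty+\|\tau_0\|_\infty,\quad M_\alpha=[\rho_0]_\alpha+[\tau_0]_\alpha .
$$

Let $u$ be bounded, Lipschitz and divergence-free, with flow $X$. Bounded weak solutions of linear transport equations are then given by integration along $X$. Suppose that $D_tf+(1+c)f=h$ with $c=c(x,t)\ge0$. Following one trajectory we obtain
\be
e^t\|f(t)\|_p\le\|f(0)\|_p+\int_0^te^s\|h\|_p\,ds,\qquad 1\le p\le\infty .
\label{tp}
\ee
The distance between two trajectories has logarithmic derivative bounded by $\|G\|_\infty$. Following a difference quotient, we obtain
\be
e^t[f(t)]_\alpha\le[f(0)]_\alpha+\int_0^te^s\big(\|G\|_\infty[f]_\alpha+[c]_\alpha\|f\|_\infty+[h]_\alpha\big)ds .
\label{ta}
\ee
The density $\rho=\rho_0\circ X^{-1}$ keeps its sign and its $L^p$ norms, and
\be
[\rho(t)]_\alpha\le[\rho_0]_\alpha\exp\int_0^t\|G\|_\infty ds .
\label{rhoa}
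\ee

\section{The Stokes coupling}
For a matrix field $f$, let $v=\cU f$ and $\mathcal Qf$ be the decaying velocity and pressure produced by the force $\dv f$, and let $\cR f=\nabla v$. The kernel of $\cU$ is smooth away from the origin and homogeneous of degree $1-d$, so $\cU$ maps $L^1\cap L^\infty$ to $L^\infty$. The operators $\cR$ and $\mathcal Q$ are Fourier multipliers of order zero. In $L^2$, $-\cR$ is the orthogonal projection on gradients of divergence-free fields. We have $\cR f=0$ when $\dv f$ is a gradient. In particular,
\be
\cR G=-G,\qquad \cR(2S)=-G .
\label{proj}
\ee
In this section and the next, $C$ depends only on $d$ and $\alpha$.

\subsection{Singular integrals}
For $2\le p<\infty$ we use the dilation invariant quantity
$$
\langle f\rangle_p=\|f\|_p^{1-\theta_p}[f]_\alpha^{\theta_p},\qquad \theta_p=\frac d{d+\alpha p}.
$$

\begin{prop}\label{si}
Let $\cK$ be a fixed multiplier whose symbol is homogeneous of degree zero and smooth on the unit sphere. For $2\le p<\infty$ and $f\in L^p\cap C^\alpha$,
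\be
\|\cK f\|_p\le Cp\|f\|_p,\qquad[\cK f]_\alpha\le C[f]_\alpha,\qquad\|\cK f\|_\infty\le Cp\langle f\rangle_p .
\label{cz}
\ee
For $f\in L^2\cap C^\alpha$ and $\rho\in C^\alpha$,
\be
[\cK(\rho f)-\rho\cK f]_\alpha\le C[\rho]_\alpha\langle f\rangle_2 .
\label{comm}
\ee
\end{prop}

\noindent{\bf Proof.} The first two inequalities are classical, and $\cK$ is a multiple of the identity plus a principal value convolution with a smooth kernel $k$ of degree $-d$ and mean zero on spheres (\cite{st}). Let $r>0$. Comparing $f$ with its averages on balls gives $\|f\|_\infty\le C(r^\alpha[f]_\alpha+r^{-d/p}\|f\|_p)$. Using the cancellation of $k$ for $|z|<r$ and H\"older's inequality for $|z|>r$, we get
\be
\sup_{h>0}\Big|\int_{|z|>h}k(z)f(x-z)dz\Big|\le C\big(r^\alpha[f]_\alpha+pr^{-d/p}\|f\|_p\big).
\label{trunc}
\ee
We choose $r$ so that $r^\alpha[f]_\alpha=r^{-d/p}\|f\|_p=\langle f\rangle_p$, and (\ref{cz}) follows.

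The commutator in (\ref{comm}) is $\int k(x-y)(\rho(y)-\rho(x))f(y)dy$. We compare its values at $x$ and $\bar x$, with $h=|x-\bar x|$. The ball $|y-x|\le2h$ contributes at most $Ch^\alpha[\rho]_\alpha\|f\|_\infty$ to each. The rest of the difference is
\begin{multline*}
\int_{|y-x|>2h}\big(k(x-y)-k(\bar x-y)\big)(\rho(y)-\rho(\bar x))f(y)dy\\
+(\rho(\bar x)-\rho(x))\int_{|y-x|>2h}k(x-y)f(y)dy .
\end{multline*}
The first integrand is at most $Ch|x-y|^{\alpha-d-1}[\rho]_\alpha\|f\|_\infty$, and the second integral is bounded by (\ref{trunc}). This proves (\ref{comm}).

\subsection{Local solutions}
A solution is a pair $(\rho,\tau)$ which is bounded in $L^1\cap C^\alpha$ on compact time intervals, is weakly continuous in time, and satisfies (\ref{ob}) in distributions with $u=\cU\tau$. By Theorem 1 of (\cite{cs}), any data in $L^1\cap C^\alpha$ have a solution on an interval $[0,T_0]$ with
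\be
T_0B\ge\varepsilon(d,\alpha)>0 .
\label{life}
\ee
Uniqueness is stated in (\cite{cs}) for small data. We need it for all data, so we include a short proof. It is an $L^2$ version of the Lagrangian method of (\cite{cs}, \cite{c}), in the spirit of (\cite{dm}).

\begin{prop}\label{local}
Solutions are unique. If the maximal time of existence $T^*$ is finite, then $\int_0^{T^*}\|G\|_\infty dt=\infty$.
\end{prop}

\noindent{\bf Proof.} Let $F=\nabla X$, and let $v,\hat\tau,\hat q$ be $u,\tau,q$ composed with $X$. Then $\partial_tF=\nabla v$, $G\circ X=(\nabla v)F^{-1}$, and (\ref{stokes}) becomes
$$
\dv\big[\big((\nabla v)F^{-1}+\hat\tau-\hat q\,\I\big)F^{-\top}\big]=0,\qquad\tr\big((\nabla v)F^{-1}\big)=0 .
$$
The functions $\nabla v,\hat\tau,\hat q$ are bounded in $L^2\cap L^\infty$, and $F-\I=O(t)$ in that space. Let $\delta$ denote the difference between two solutions with the same data. Then $-\Delta\delta v+\nabla\delta\hat q=\dv f$ and $\dv\delta v=g$, where
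$$
|f|+|g|\le C't\,(|\nabla\delta v|+|\delta\hat q|)+C'(|\delta F|+|\delta\hat\tau|)
$$
and $C'$ depends on the bounds for the solutions. For small $t$, Plancherel's theorem gives $\|\nabla\delta v\|_2\le C'(\|\delta F\|_2+\|\delta\hat\tau\|_2)$. Both solutions have $\rho\circ X=\rho_0$, so
$$
|\partial_t\delta F|+|\partial_t\delta\hat\tau|\le C'(|\nabla\delta v|+|\delta F|+|\delta\hat\tau|).
$$
By Gronwall's inequality $\delta F$, $\delta\hat\tau$ and $\nabla\delta v$ vanish for a short time, and so does $\delta v$, which decays at infinity. Repeating the argument gives uniqueness.

If $T^*$ and $\int_0^{T^*}\|G\|_\infty dt$ are finite, then (\ref{tp}) bounds $\tau$ in $L^1\cap L^\infty$. Because $[G]_\alpha\le C[\tau]_\alpha$, (\ref{ta}) and (\ref{rhoa}) then give a linear Gronwall inequality for $[\tau]_\alpha$. Thus the norms stay bounded, and (\ref{life}) extends the solution past $T^*$. This ends the proof.

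\subsection{Evolution of the gradient}
We first commute $\cR$ with $u\cdot\nabla$. Take $f\in H^1$, and put $H=\cR f$ and $Y=H+f-(\mathcal Qf)\I$, so that $\dv Y=0$. The matrix
$$
(u\cdot\nabla Y-YG^\top)_{ij}=\partial_k(u^kY_{ij}-u^jY_{ik})
$$
is divergence-free. Hence $\cR(u\cdot\nabla H)=\cR(YG^\top)-\cR(u\cdot\nabla f)$. The matrix $W=u\cdot\nabla H+HG=\nabla(Hu)$ is a gradient, with trace $\tr(HG)$. By the Helmholtz decomposition, $W=-\cR W+\nabla^2\Delta^{-1}\tr W$. Combining these facts,
\be
u\cdot\nabla\cR f-\cR(u\cdot\nabla f)=\nabla^2\Delta^{-1}\tr(HG)-HG-\cR(HG+YG^\top).
\label{id}
\ee
Both sides are continuous from $L^2$ to $H^{-1}$, so we may take $f=\tau$, $H=G$. Applying $\cR$ to (\ref{ob}) we arrive at
\be
D_tG+G=\cR(2\rho S)+\cN,
\label{Geq}
\ee
where $\cN$ is the sum of $\cR(G\tau+\tau G^\top)$ and the right side of (\ref{id}). With
$$
a(t)=\|\tau\|_\infty+\|G\|_\infty+\|q\|_\infty,
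$$
the inequalities (\ref{cz}) give
\be
\|\cN\|_2\le Ca\|G\|_2,\qquad[\cN]_\alpha\le Ca[\tau]_\alpha .
\label{N}
\ee
Let $\mathcal C=\cR(2\rho S)-\rho\cR(2S)$. In view of (\ref{proj}) we can write (\ref{Geq}) as
\be
D_tG+(1+\rho)G=\mathcal C+\cN .
\label{Gdamp}
\ee
The term $2\rho S$ then cancels in the equation for $\Theta=\tau+2S$:
\be
D_t\Theta+\Theta=G\tau+\tau G^\top+\mathcal C+\mathcal C^\top+\cN+\cN^\top .
\label{Theta}
\ee
A combination of vorticity and stress is used for a similar purpose in (\cite{er}). We can now state the estimates for densities of any size.

\begin{prop}\label{apriori}
Let $\rho_0\ge0$, and consider a solution on $[0,T]$ with $\int_0^T\|G\|_\infty dt\le1$. Put
$$
\Lambda=\exp\Big(1+\int_0^Ta\,dt\Big),\qquad\zeta=\|G_0\|_2^{1-\theta_2}M_\alpha^{\theta_2},\qquad\bar\tau=e^{-t}\tau_0\circ X^{-1},
$$
where $G_0=\cR\tau_0$. Then, on $[0,T]$,
\begin{align}
\|G(t)\|_2&\le\Lambda^C\|G_0\|_2\,e^{-t},\label{e1}\\
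[\tau(t)]_\alpha&\le\Lambda^CM_\alpha(1+\zeta t)^{1+\frac d{2\alpha}}e^{-t},\label{e2}\\
\|\tau(t)-\bar\tau(t)\|_2&\le\Lambda^C\|G_0\|_2(1+\|\rho_0\|_\infty t)\,e^{-t}.\label{e3}
\end{align}
\end{prop}

\noindent{\bf Proof.} We multiply (\ref{Geq}) by $G$ and integrate. This is legitimate because $G\circ X$ is Lipschitz in time with values in $L^2$. Since $\cR$ is selfadjoint,
$$
\int\cR(2\rho S):G\,dx=-2\int\rho|S|^2dx\le0,
$$
and (\ref{e1}) follows from (\ref{N}).

Write $\theta=\theta_2$ and $m=e^t([G]_\alpha+[\Theta]_\alpha)$, which is comparable to $e^t[\tau]_\alpha$. We apply (\ref{ta}) to (\ref{Gdamp}) and (\ref{Theta}), and use (\ref{rhoa}), (\ref{comm}), (\ref{N}), (\ref{e1}). The result is
$$
m(t)\le CM_\alpha+C\int_0^t\big(am+\Lambda^CM_\alpha\|G_0\|_2^{1-\theta}m^\theta\big)ds=:\bar m(t).
$$
Thus $(\bar m^{1-\theta})'\le Ca\,\bar m^{1-\theta}+C\Lambda^CM_\alpha^{1-\theta}\zeta$. This gives (\ref{e2}), because $(1-\theta)^{-1}=1+d/(2\alpha)$.

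Finally, $\tau-\bar\tau$ vanishes initially and $\|(D_t+1)(\tau-\bar\tau)\|_2\le2(a+\|\rho_0\|_\infty)\|G\|_2$. So (\ref{e3}) follows from (\ref{tp}) and (\ref{e1}), and the proposition is proved.

\section{Small data}
There are two ways to control the term $2\rho S$ in (\ref{ob}). We can absorb it in the damping, in an $L^p$ space adapted to the size of $\rho_0$, or we can use its sign through Proposition \ref{apriori}. They lead to the two conditions below.

\begin{thm}\label{global}
Let $d\ge2$ and $0<\alpha<1$. There exists $c=c(d,\alpha)>0$ with the following property. Let $\rho_0,\tau_0\in L^1\cap C^\alpha$, with $\rho_0\ge0$, and let $u_0=\cU\tau_0$. Assume either that
\be
\|\rho_0\|_\infty+\|\tau_0\|_p^{1-\theta_p}M_\alpha^{\theta_p}\le\frac cp\quad\mbox{for some }p\in[2,\infty),
\label{H1}
\ee
or that
\be
\big((1+\|\rho_0\|_\infty)\|\nabla u_0\|_2\big)^{1-\theta_2}M_\alpha^{\theta_2}\le c\,e^{-\langle\tau_0\rangle_2/c}.
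\label{H2}
\ee
Then (\ref{ob}, \ref{stokes}) has a unique global solution. It obeys
\be
\int_0^\infty\|\nabla u\|_\infty dt\le1,\qquad[\rho(t)]_\alpha\le e[\rho_0]_\alpha,\qquad\|\tau(t)\|_\infty\le e^2M_\infty,
\label{bounds}
\ee
and, with $K$ depending only on $d,\alpha,M_1,M_\infty,M_\alpha$,
\be
\|\nabla u(t)\|_2\le Ke^{-t},\qquad
\|\tau(t)\|_{L^1\cap C^\alpha}+\|\nabla u(t)\|_{C^\alpha}\le K(1+t)^{1+\frac d{2\alpha}}e^{-t}.
\label{decay}
\ee
\end{thm}

\begin{rmk}
The smallness of $B$ implies (\ref{H1}). Indeed, let $\lambda=M_\infty^{-1}M_\alpha^{\frac d{d+\alpha}}M_1^{\frac\alpha{d+\alpha}}$ and $p=2+\log(1+\lambda)$. From $\|\tau_0\|_p\le M_\infty^{1-1/p}M_1^{1/p}$ we get
$$
\|\tau_0\|_p^{1-\theta_p}M_\alpha^{\theta_p}\le M_\infty\lambda^{\frac{d+\alpha}{d+\alpha p}}\le CM_\infty,
$$
and $pM_\infty\le2B$. Thus the theorem contains Theorem 2 of (\cite{cs}).
\end{rmk}

\begin{rmk}
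Let $\rho_0\ge0$ and $\tau_*$ be of any size in $L^1\cap C^\alpha$, with $\dv\tau_*$ a gradient. For $\tau_0=\tau_*+\tau_1$ we have $\|\nabla u_0\|_2\le\|\tau_1\|_2$. So (\ref{H2}) holds for $\tau_1$ in any bounded set of $C^\alpha$, once $\|\tau_1\|_2$ is small enough. The exact solution $u=0$, $\tau=e^{-t}\tau_*$ shows that the exponential rate for $\tau$ in (\ref{decay}) is optimal.
\end{rmk}

\noindent{\bf Proof.} If $\tau_0=0$ the solution is stationary, so we assume $\tau_0\ne0$.

Suppose that (\ref{H1}) holds. The system and the condition are invariant under dilations of $x$, so for this step we may assume $\|\tau_0\|_p=M_\alpha=\mu$, with $p(\mu+\|\rho_0\|_\infty)\le c$. Let $n=\|\tau\|_p+[\tau]_\alpha$. By (\ref{cz}), $a+\|G\|_p+[G]_\alpha\le Cpn$. As long as $\int_0^t\|G\|_\infty ds\le1$, the estimates (\ref{tp}), (\ref{ta}), (\ref{rhoa}) applied to (\ref{ob}) give
$$
e^tn(t)\le2\mu+Cp\int_0^t(n+\mu+\|\rho_0\|_\infty)\,e^sn\,ds=:\bar n(t).
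$$
As long as also $\bar n\le4\mu e^t$, we have $\bar n'\le5Cc\,\bar n\le\bar n/2$ for small $c$. Then $\bar n\le2\mu e^{t/2}$ and $\int_0^ta\,ds\le Cp\mu\le1/2$. Both provisional bounds are improved, so they persist. By Proposition \ref{local} the solution is global, with $\int_0^\infty a\,dt\le1$.

Suppose now that (\ref{H2}) holds, and call its left side $Z$. Note that $\zeta\le Z\le1$. Let $T<T^*$ be such that
\be
\int_0^T\big(\|G\|_\infty+\langle\tau-\bar\tau\rangle_2\big)dt\le1 .
\label{boot}
\ee
On $[0,T]$ we have $\|\bar\tau\|_2=e^{-t}\|\tau_0\|_2$ and $[\bar\tau]_\alpha\le e^{1-t}[\tau_0]_\alpha$. By (\ref{cz}), $a\le C(\langle\bar\tau\rangle_2+\langle\tau-\bar\tau\rangle_2)$, and therefore $\int_0^Ta\,dt\le C(1+\langle\tau_0\rangle_2)$. Proposition \ref{apriori} and $\|G\|_\infty\le C\langle G\rangle_2$ yield
$$
\|G\|_\infty+\langle\tau-\bar\tau\rangle_2\le e^{C(1+\langle\tau_0\rangle_2)}Z\,(1+t)^Ce^{-t}.
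$$
For small $c$ the integral in (\ref{boot}) is then at most $1/2$. So (\ref{boot}) holds for all $T<T^*$, and $T^*=\infty$.

In both cases $\int_0^\infty\|G\|_\infty dt\le1$, and $\int_0^\infty a\,dt$ is bounded in terms of the data. The rest of (\ref{bounds}) follows from (\ref{rhoa}) and (\ref{tp}). Proposition \ref{apriori} holds for all time, and with (\ref{cz}) it gives (\ref{decay}), except for the $L^1$ norm. For that we use (\ref{tp}) and
$$
\|(D_t+1)\tau\|_1\le2(\|\tau\|_2+\|\rho_0\|_2)\|G\|_2\le Ke^{-t}.
$$
This completes the proof.

\section{Large data}
We now show that singularities appear once $B$ exceeds a fixed constant, however small $M_\infty$ is. We use data of the form
\be
\tau_0=\varphi\,e_1\otimes e_1,\qquad\rho_0=\eta\varphi,\qquad\varphi\ge0,
\label{data}
\ee
with $\eta>0$ constant. Then $\sigma_0=\rho_0\,\mathrm{diag}(1+\eta^{-1},1,\dots,1)$ is the stress of a Gaussian distribution of dumbbells which has the same covariance at every point.

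\begin{thm}\label{blow}
Let $d\ge2$. There exist positive constants $\eta,\alpha_0,C$, depending only on $d$, such that the following holds for every $T\in(0,\eta]$ and every integer $N\ge1$.

(a) There are data (\ref{data}), with $\varphi\in C^{\alpha_0}(\R^d)\cap C^1(\R^d\setminus\{0\})$ compactly supported, which satisfy
\be
M_\infty\le\frac C{NT},\qquad B\le\frac CT
\label{size}
\ee
for all $\alpha\in(0,\alpha_0]$, and whose solution has maximal time of existence $T$. For $t$ close to $T$,
\be
\frac1{C(T-t)}\le\|\tau(t)\|_\infty\le\frac C{T-t}.
\label{rate}
\ee

(b) There are data (\ref{data}), with $\varphi\in C^1_c(\R^d)$, which satisfy (\ref{size}) for all $\alpha\in(0,1)$, and whose solution exists on $[0,T]$ and obeys $\|\tau(T)\|_\infty\ge(CT)^{-1}e^{N/C}$.
\end{thm}

\begin{rmk}
Take $T=\eta$ and $N\to\infty$. If $g$ is positive, increasing and $g(\lambda)=o(\log\lambda)$, then (\ref{size}) implies $M_\infty g(\lambda)\to0$, with $\lambda$ as in Remark 1. So the logarithm in (\ref{B}) cannot be replaced by $g$: global existence would fail for $\alpha\le\alpha_0$, and the bound $\|\tau(t)\|_\infty\le CM_\infty$ would fail for every $\alpha$. Part (a) also shows that the life span (\ref{life}) is sharp up to a constant for $\alpha\le\alpha_0$.
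\end{rmk}

\begin{rmk}
The exponent $\alpha_0$ given by the proof is small. We do not know whether blow up occurs for all $\alpha<1$.
\end{rmk}

The proof occupies the rest of the section. We construct, for $0\le t<1$, a solution of
\be
D_t\rho=0,\qquad D_t\sigma=G\sigma+\sigma G^\top-T(\sigma-\rho\I),\qquad u=\cU\sigma .
\label{unit}
\ee
Then $T^{-1}(\rho,\sigma-\rho\I)(x,t/T)$ solves (\ref{ob}, \ref{stokes}).

\subsection{One layer}
We write $x=(x_1,x')$ and
$$
b=\frac d{d-1}\in(1,2],\qquad\Pi=\I-e_1\otimes e_1,\qquad J=\I-b\Pi .
$$
All scalar, vector and matrix fields below are equivariant under the group $O(1)\times O(d-1)$ acting on $(x_1,x')$. Let $\Sigma$ be such a matrix field, bounded and compactly supported away from the origin. Then $v=\cU\Sigma$ is smooth near the origin and vanishes there. The matrix $\nabla v(0)$ is traceless and commutes with the group. Therefore
$$
\nabla v(0)=\ell(\Sigma)J,\qquad\ell(\Sigma):=\partial_1v^1(0).
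$$
Up to a dilation, which does not change $\ell$, running the linear flow $Jx$ backward for a time $y$ turns the stress $\Phi\,e_1\otimes e_1$ into $e^{-2y}\Phi_y\,e_1\otimes e_1$, where $\Phi_y(x)=\Phi(e^{by}x_1,x')$. We need a layer which produces positive strain over a long range of $y$, and very little negative strain at any $y$.

\begin{prop}\label{profile}
There exists an invariant function $\Phi\in C_c^\infty(\{1<|x'|<2\})$, $\Phi\ge0$, such that $\Gamma(y)=e^{-2y}\ell(\Phi_y\,e_1\otimes e_1)$ obeys
\be
5\cdot{\bf 1}_{[0,14]}(y)-\frac{e^{-2y}}{128}\le\Gamma(y)\le6+\frac{e^{-2y}}{128},\qquad y\ge0 .
\label{Gamma}
\ee
\end{prop}

\noindent{\bf Proof.} The fundamental solution $U$ of the Stokes system satisfies, for all $d\ge2$,
$$
\partial_1U_{11}(x)=\frac{x_1(|x|^2-dx_1^2)}{2|\mathbb S^{d-1}|\,|x|^{d+2}} .
$$
For $\Sigma=\Phi\,e_1\otimes e_1$ we have $v^1=U_{11}*\partial_1\Phi$, so
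$$
\ell(\Phi\,e_1\otimes e_1)=\frac1{2|\mathbb S^{d-1}|}\int\frac{(d-1)x_1^2-|x'|^2}{|x|^{d+2}}\,x_1\partial_1\Phi\,dx .
$$
We take $\Phi=f(\log(|x_1|/|x'|))\,h(|x'|)$, with nonnegative $f\in C_c^\infty(\R)$ and $h\in C_c^\infty(1,2)$, normalized by $\int h(|x'|)|x'|^{1-d}dx'=|\mathbb S^{d-1}|$. We substitute $|x_1|=r|x'|$ and use
$$
\frac{(d-1)r^2-1}{(1+r^2)^{(d+2)/2}}=-\frac d{dr}\,\frac r{(1+r^2)^{d/2}} .
$$
An integration by parts in $z=\log r$ gives
\be
\Gamma(y)=e^{-2y}\int_\R f''(z+by)\kappa(z)dz,\qquad\kappa(z)=\frac{e^z}{(1+e^{2z})^{d/2}}>0 .
\label{conv}
\ee

Fix $0<\beta<2/b$ with $6e^{-14(2-b\beta)}>5$. Because $2/b\le d-1$, the integral $c_\beta=\int e^{\beta z}\kappa\,dz$ is finite. Take $\psi\in C_c^\infty(\R)$ with $0\le\psi\le6e^{\beta z}/c_\beta$, and with equality on the right on a long interval centered at zero. Then
$$
0\le e^{-2y}\int\psi(z+by)\kappa(z)dz\le6e^{-(2-b\beta)y}\le6 .
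$$
If the interval is long enough, the expression containing $\psi$ is at least $5$ for $0\le y\le14$.

Let $f_0(z)=\int_{-\infty}^z(z-z')\psi(z')dz'$. This function is nonnegative, vanishes near $-\infty$ and is affine near $+\infty$. Put $f(z)=f_0(z)\chi_0(z/Z)$, where $\chi_0\ge0$ is smooth, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. Then $\|f''-\psi\|_\infty=O(1/Z)$ as $Z\to\infty$. Since $\kappa\in L^1$, (\ref{Gamma}) follows from (\ref{conv}) for large $Z$. This proves the proposition.

\subsection{Nested layers}
We fix $\Phi$, and $L$ such that $|x_1|\le L$ on its support. Let
$$
\Omega=\{\xi:\ |\xi_1|\le2L,\ \tfrac12\le|\xi'|\le3\}.
$$
We fix a smooth radial cutoff $\chi$, equal to $1$ near $\Omega$ and supported in $\{\frac14\le|\xi|\le L'\}$, and we set $\delta=1/(16L')$. These objects depend only on $d$. We will choose a large $K\ge1$ and then $\eta\in(0,\frac14]$ with $K\eta$ small, both in terms of $d$. Until these choices are made, $C$ denotes constants which depend only on $d$, provided $K\eta$ is small enough.

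The layers are indexed by all $n\ge0$ in case (a), and by $0\le n\le3N$ in case (b). Their final amplitudes $\e_n$ are defined by
$$
Q_0=1,\qquad\e_n=\min\{\eta Q_n,\ Q_n^2/N\},\qquad Q_{n+1}=Q_n+\e_n .
$$
If $Q_n\le\eta N$, then $Q_n^{-1}-Q_{n+1}^{-1}\ge1/(2N)$. This cannot hold for all $n\le2N$, and $Q_n$ increases. Hence
\be
\e_n=\eta Q_n\quad\mbox{for }n\ge2N,\qquad Q_n\ge(1+\eta)^{n-2N}\quad\mbox{for all }n .
\label{Q}
\ee
For $0\le t\le1$ we put
$$
s=1-t,\qquad\omega_n(t)=1+sQ_n,\qquad E_n(t)=\e_n\omega_n^{-3}.
$$
Since $1\le\e_{n+1}/\e_n\le(1+\eta)^2$ and $1\le\omega_{n+1}/\omega_n\le1+\eta$, the definitions give
\be
\frac12\le\frac{E_{n+1}}{E_n}\le2,\qquad\int_0^1E_ndt\le\eta,\qquad E_n\le\min\Big\{\frac\eta s,\ \frac1{NQ_ns^3}\Big\}.
\label{E}
\ee

Let $\cS$ be the set of sequences $(\Sigma_n)$ of continuous, equivariant, symmetric matrix fields on $\R^d\times[0,1]$, supported in $\Omega\times[0,1]$, such that for all $n$ and $t$
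\be
\|\Sigma_n(t)\|_{C^{1/2}}\le KE_n(t),
\label{S1}
\ee
\be
\e_n\big(5\cdot{\bf 1}_{\{sQ_n\le2\}}-\omega_n^{-2}\big)\le\ell(\Sigma_n(t))\le7\e_n .
\label{S2}
\ee
With the topology of uniform convergence of each component, $\cS$ is a closed convex subset of a Fr\'echet space. For large $K$ it is not empty, because it contains the sequence
$$
\Sigma_n=\e_n\min\{5,135\,\omega_n^{-3}\}\,\Gamma(0)^{-1}\Phi\,e_1\otimes e_1 .
$$

Given an element of $\cS$, we define the strain acting on the $n$-th layer, the stretching still ahead of that layer, and its radius:
$$
A_n=\sum_{m<n}\ell(\Sigma_m),\qquad y_n(t)=\int_t^1A_ndt',\qquad R_n=\delta^ne^{(b-1)y_n}.
$$
To bound $A_n$ from below we use the telescoping sum
$$
h_n:=\sum_{m<n}\frac{\e_m}{\omega_m\omega_{m+1}}=\frac{Q_n}{1+sQ_n}-\frac1{1+s}\le\min\{Q_n-1,\ 1/s\}.
$$
We have $\sum_{m<n}\e_m\omega_m^{-2}\le2h_n$. The sum of $\e_m$ over those $m<n$ for which $sQ_m\le2$ is at least $\min\{Q_n,2/s\}-1\ge h_n$. Thus (\ref{S2}) gives
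\be
0\le3h_n\le A_n\le7Q_n .
\label{A}
\ee
Integrating in time, we get $3\log(\omega_n/(1+s))\le y_n\le7sQ_n$. In particular,
\be
e^{-y_n}\le8\omega_n^{-3},\qquad\mbox{and}\qquad y_n\le14\ \mbox{ if }\ sQ_n\le2 .
\label{y}
\ee
For fields supported in $\Omega$ we have $|\ell(\Sigma)|\le C\|\Sigma\|_\infty$. So $|y_{n+1}-y_n|\le CK\eta\le\log2$, by (\ref{E}) and (\ref{S1}). As $y_0=0$ and $y_n\ge0$, we deduce
\be
R_{n+1}\le2\delta R_n,\qquad\delta^n\le R_n\le(2\delta)^n .
\label{R}
\ee
The sets $R_n\Omega$ are therefore disjoint. We define
\be
\sigma(x,t)=\sum_n\Sigma_n(x/R_n,t),\qquad u(x,t)=\sum_nR_nv_n(x/R_n,t),\qquad v_n=\cU\Sigma_n .
\label{sum}
\ee
Near the $n$-th layer, the deviation of $u$ from a linear flow is
$$
w_n(\xi,t)=\chi(\xi)\big(R_n^{-1}u(R_n\xi,t)-A_nJ\xi\big).
$$
We claim that
\be
\|w_n(t)\|_{C^{1,1/2}}\le CKE_n(t),\qquad\mbox{and so}\qquad\int_0^1\|w_n\|_{C^{1,1/2}}dt\le CK\eta .
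\label{w}
\ee
Indeed, let $r=R_n/R_m$. For $m<n$, the $m$-th layer contributes $\chi\,r^{-1}(v_m(r\xi)-r\nabla v_m(0)\xi)$. Here $|r\xi|\le\frac18$, and on that ball the $C^3$ norm of $v_m$ is at most $CKE_m$. By Taylor's formula the contribution is at most $CrKE_m$ in $C^2$. For $m>n$ the contribution is $\chi\,r^{-1}v_m(r\xi)$, with $|r\xi|\ge2L'$. By the decay of the kernel of $\cU$ it is at most $Cr^{-d}KE_m$ in $C^2$. For $m=n$ we use (\ref{cz}) with exponent $\frac12$. By (\ref{E}) and (\ref{R}), the contribution is in all cases at most $CK(4\delta)^{|m-n|}E_n$. Summing in $m$ proves (\ref{w}).

\subsection{The fixed point}
We now transport each layer by $u$. In the variable $\xi=x/R_n$, at points where $\chi=1$, the operator $D_t$ becomes
$$
\mathcal D_n=\partial_t+(bA_n\xi_1e_1+w_n)\cdot\nabla_\xi,
$$
because $\dot R_n=-(b-1)A_nR_n$. Near $\Omega$ the velocity gradient is
$$
G=A_n\I+H_n,\qquad H_n:=\nabla w_n-bA_n\Pi .
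$$
We solve two linear problems on $\R^d\times[0,1]$. The first is scalar and has final data:
\be
\mathcal D_n\phi_n=0,\qquad\phi_n(\cdot,1)=\Phi .
\label{phi}
\ee
The second is for a symmetric matrix and has initial data:
\be
\begin{gathered}
\mathcal D_nP_n=H_nP_n+P_nH_n^\top-TP_n+T\eta\,e^{2y_n(t)-2y_n(0)}\I,\\
P_n(\cdot,0)=e_1\otimes e_1+\eta\I .
\end{gathered}
\label{P}
\ee
The new layers are
\be
\widetilde\Sigma_n=\e_ne^{-2y_n}\phi_nP_n .
\label{map}
\ee
They are equivariant, by the uniqueness of solutions of (\ref{phi}) and (\ref{P}).

\begin{prop}\label{fixed}
One can choose $K$ and $\eta$, depending only on $d$, so that for all $N\ge1$ and $0<T\le\eta$ the map $(\Sigma_n)\mapsto(\widetilde\Sigma_n)$ has a fixed point in $\cS$.
\end{prop}

\noindent{\bf Proof.} Let $\Xi(t';t,\xi)$ be the characteristic of $\mathcal D_n$ which passes through $\xi$ at time $t$. Because $A_n\ge0$, the linear part of the vector field does not expand backward in time. By (\ref{w}), the Lipschitz constant of $\Xi(t';t,\cdot)$ is at most $2$ for $t'\le t$, and at most $2e^{by_n(t)}$ for $t'=1$. The component $w_n^1$ is odd in $\xi_1$, so $|w_n^1|\le\|\nabla w_n\|_\infty|\xi_1|$. Consequently
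$$
\Xi_1(1;t,\xi)=e^{by_n(t)}\xi_1\,(1+O(K\eta)),\qquad\Xi'(1;t,\xi)=\xi'+O(K\eta).
$$
It follows that $\phi_n(\xi,t)=\Phi(\Xi(1;t,\xi))$ is supported in $\Omega$. Wherever $\phi_n$ or $\Phi_{y_n}$ is not zero we have $e^{by_n}|\xi_1|\le2L$, so the two arguments of $\Phi$ differ by $O(K\eta)$. Thus
\be
\|\phi_n-\Phi_{y_n}\|_\infty\le CK\eta,\qquad\|\nabla\phi_n\|_\infty\le Ce^{2y_n},\qquad\|\phi_n\|_{C^{1/2}}\le Ce^{y_n}.
\label{phib}
\ee
We used $b\le2$ for the second bound and interpolation for the third.

Next, let $Z=P_n-e_1\otimes e_1$. Since $\Pi e_1=0$, the terms of (\ref{P}) which contain the factor $A_n$ add up to $-bA_n(\Pi Z+Z\Pi)$. Their scalar product with $Z$ is not positive. Along a characteristic we therefore have
$$
\frac d{dt}|Z|\le(2\|\nabla w_n\|_\infty+CT)(1+|Z|).
$$
With $|Z(0)|\le C\eta$ and $T\le\eta$, this gives $|Z|\le CK\eta$. Now let $\widehat P$ be the difference of the values of $P_n$ on the characteristics which reach $\xi$ and $\bar\xi$ at time $t$. It vanishes initially. At earlier times the two characteristics are at most $2|\xi-\bar\xi|$ apart, and the same sign gives
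$$
\frac d{dt'}|\widehat P|\le2\|\nabla w_n\|_\infty|\widehat P|+C[\nabla w_n]_{1/2}|\xi-\bar\xi|^{1/2}.
$$
By (\ref{w}) we conclude that
\be
\|P_n(t)-e_1\otimes e_1\|_{C^{1/2}}\le CK\eta .
\label{Pb}
\ee

From (\ref{phib}), (\ref{Pb}) and (\ref{y}) we obtain
$$
\|\widetilde\Sigma_n\|_{C^{1/2}}\le C_1\e_ne^{-y_n}\le8C_1E_n,\qquad
|\ell(\widetilde\Sigma_n)-\e_n\Gamma(y_n)|\le C_2K\eta\,\e_ne^{-2y_n},
$$
where $C_1,C_2$ depend only on $d$. We fix $K\ge8C_1$, large enough for $\cS$ to be nonempty. Then we fix $\eta$ so that $C_2K\eta\le1/128$, the right side of (\ref{Pb}) is at most $\frac14$, and the earlier smallness requirements on $K\eta$ hold. The new layers satisfy (\ref{S1}). They also satisfy (\ref{S2}), by (\ref{Gamma}) and (\ref{y}), because $e^{-2y_n}/64\le\omega_n^{-2}\le1$. So the map sends $\cS$ into itself.

For fixed $n$, the quantities $A_n$ and $\|w_n\|_{C^1}$ are bounded uniformly on $\cS$. Hence $\widetilde\Sigma_n$ is uniformly Lipschitz along characteristics, and these have bounded speed in $\Omega$. Together with (\ref{S1}), this gives equicontinuity in $(\xi,t)$. The image of $\cS$ is thus relatively compact.

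If a sequence converges in $\cS$, then by interpolation each component converges in $C([0,1];C^{1/4})$. Then $A_n$ and $R_n$ converge uniformly. The contribution of each layer to $w_n$ converges in $C([0,1];C^1)$, and so does $w_n$, by the geometric bound in the proof of (\ref{w}). The characteristics, $\phi_n$ and $P_n$ then converge locally uniformly. So the map is continuous, and the Schauder--Tychonoff theorem provides a fixed point. This ends the proof of the proposition.

\subsection{Blow up}
\noindent{\bf Proof of Theorem \ref{blow}.} We take the fixed point, define $\sigma$ and $u$ by (\ref{sum}), and set
$$
\rho(x,t)=\sum_n\rho_n(x/R_n,t),\qquad\rho_n=\eta\,\e_ne^{-2y_n(0)}\phi_n .
$$
(In this paragraph and the next, the subscript on $\rho$ labels the layer.) Since $\dot y_n=-A_n$, the equations (\ref{phi}), (\ref{P}), (\ref{map}) give $\mathcal D_n\rho_n=0$ and
$$
\mathcal D_n\Sigma_n=(A_n\I+H_n)\Sigma_n+\Sigma_n(A_n\I+H_n)^\top-T(\Sigma_n-\rho_n\I).
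$$
These functions are supported in $\Omega$, near which $\chi=1$. So each layer solves the two transport equations of (\ref{unit}) with the velocity $u$. At $t=0$ the pair $(\rho,\sigma-\rho\I)$ has the form (\ref{data}). It is compactly supported, and it is $C^1$ away from the origin.

By (\ref{phib}), (\ref{y}) and $y_n(0)\ge y_n(t)$, we have $\|\rho_n\|_{C^{1/2}}\le CE_n$, as for $\Sigma_n$. We define $\alpha_0\in(0,\frac12)$ by $\delta^{-\alpha_0}=1+\eta$. The H\"older seminorm of a sum of functions with disjoint supports is at most twice the supremum of their seminorms. For $\alpha\le\alpha_0$ and $t<1$, (\ref{Q}), (\ref{E}) and (\ref{R}) give
\be
\begin{gathered}
\|(\rho,\sigma)\|_{L^1\cap L^\infty}\le C\sup_nE_n\le\frac C{Ns^3},\\
[(\rho,\sigma)]_\alpha\le C\sup_nE_n\delta^{-n\alpha_0}\le\frac{C(1+\eta)^{2N}}{Ns^3}.
\end{gathered}
\label{final}
\ee
The series for $\rho$ and $\sigma$ converge uniformly on compact subintervals of $[0,1)$, and $u=\cU\sigma$. Thus $(\rho,\sigma)$ solves (\ref{unit}) on $[0,1)$ in the class $L^1\cap C^\alpha$.

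At $t=0$, (\ref{final}) gives
\be
M_1+M_\infty\le\frac CN,\qquad M_\alpha\le\frac{Ce^{CN}}N .
\label{M}
\ee
The expression (\ref{B}) is increasing in $M_1$, $M_\infty$ and $M_\alpha$. Therefore $B\le CN^{-1}(1+\log(1+e^{CN}))\le C$. Multiplying the data by $T^{-1}$ multiplies $B$ by $T^{-1}$, and this gives (\ref{size}).

In case (a), $\|\tau(t)\|_\infty\le C\sup_nE_n\le C/s$ by (\ref{E}). For the lower bound we evaluate $\tau_{11}=\sigma_{11}-\rho$ at a point of the $n$-th layer where $\phi_n=\max\Phi$. By (\ref{Pb}) and $\eta\le\frac14$,
\be
\|\tau(t)\|_\infty\ge\tfrac12\,\e_ne^{-2y_n(t)}\max\Phi .
\label{low}
\ee
If $s\le1/Q_{2N}$, there is $n\ge2N$ with $1\le sQ_n\le2$. For this $n$ we have $y_n\le14$ and $\e_n\ge\eta/s$, so $\|\tau(t)\|_\infty\ge1/(Cs)$. After the rescaling these two bounds become (\ref{rate}). By Proposition \ref{local} there is no other solution with the same data, so the maximal time of existence is $T$.

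In case (b) the sums are finite, and the solution is bounded in $C^{1/2}$ on all of $[0,1]$. By (\ref{phib}) and (\ref{R}) the data are $C^1$, with gradient at most
$$
C\max_{n\le3N}\e_n\delta^{-n}\le CN^{-1}e^{CN}.
$$
So (\ref{M}), and with it (\ref{size}), holds for every $\alpha<1$. Since $G$ is bounded, Proposition \ref{local} shows that the solution stays in each of these classes up to the final time. Finally, we use (\ref{low}) at $t=1$ with $n=3N$, where $y_n=0$ and $\e_n\ge\eta(1+\eta)^N$. This gives the stated growth and completes the proof of the theorem.

\end{document}
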